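\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\Aff{\mathbb{A}}
\def\Gm{\mathbb{G}_m}
\def\gen{\mathfrak{g}}
\def\ten{\mathfrak{t}}
\def\Ib{\mathbf{I}}
\def\Hb{\mathbf{H}}
\def\Yb{\overline{Y}}
\def\Rb{\overline{R}}
\def\ad{\mathrm{ad}}
\def\ch{\mathrm{ch}}
\def\Gr{\mathrm{Gr}}
\def\Hom{\mathrm{Hom}}
\def\IC{\mathrm{IC}}
\def\Dol{\mathrm{Dol}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{theore}{Theorem}
\numberwithin{equation}{section}
\newcommand{\pt}[1]{\vspace{.15in}\paragraph{\textbf{#1}}}

\title{Hecke operators, character varieties and $P=W$ for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $P=W$ conjecture for the intersection cohomology of the character
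variety of a compact Riemann surface of genus $g\geq 2$, for every connected
complex reductive group. We show that both filtrations are split by one
operator, which is built from Hecke modifications at a moving point of the
curve. No generation statement for the cohomology is used. We also prove the
curious hard Lefschetz theorem for these varieties.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\pt{0.1.} Fix a compact Riemann surface $X$ of genus $g\geq 2$ and a connected
complex reductive group $G$. Two algebraic varieties are attached to these
data: the character variety
$$M_B=\Hom(\pi_1X,G)/\!\!/G,$$
and the moduli space $M_\Dol$ of semistable $G$-Higgs bundles with vanishing
rational first Chern class. Nonabelian Hodge theory gives a homeomorphism
between them \cite{Si1}, which identifies their intersection cohomology.

Each algebraic structure leaves a filtration on this space. The first one is the
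weight filtration $W$ of $IH^*(M_B)$. The second one comes from the Hitchin map
$h:M_\Dol\to A$. Put $d=\dim A$, and normalize the intersection complex $\IC$ so
that it equals $\QQ$ on the smooth locus. The \textit{perverse filtration} is
$$P_k\,IH^*(M_\Dol)=\mathrm{Im}\big(H^*(A,{}^p\tau_{\leq k+d}\,Rh_*\IC)\to
IH^*(M_\Dol)\big).$$
The $P=W$ conjecture asserts that $P_k=W_{2k}$.

\pt{0.2.} The conjecture was made by de Cataldo, Hausel and Migliorini for the
twisted character varieties of $GL_n$, $SL_n$ and $PGL_n$ in coprime degree, and
they proved it in rank two \cite{dCHM}. For $GL_n$ and $PGL_n$ it was then proved
in genus two in \cite{dCMS1}, and in general by Maulik and Shen \cite{MS} and by
Hausel, Mellit, Minets and Schiffmann \cite{HMMS}; see also \cite{MSY}. The case
of $SL_n$ with $n$ prime follows by \cite{dCMS2}.

Outside type $A$ there is no analogue of the coprime case. The formulation by
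intersection cohomology is due to de Cataldo and Maulik \cite{dCM}. Felisetti and
Mauri \cite{FM} proved it for $GL_n$ and $SL_n$ in genus one, and for $n=g=2$. For
$GL_n$ it is closely related to BPS cohomology, see \cite{Da}, on which Hecke
operators have recently been studied in \cite{DHKSV}. We know of no case in genus
$g\geq2$ where it was established for a simple group which is not of type $A$.

The proofs for $GL_n$ rely on Markman's theorem that tautological classes
generate the cohomology. The weights of these classes are known \cite{Sh}, so the
problem becomes one about Higgs bundles alone. No such description of
$IH^*(M_B)$ is available for a general group.

\pt{0.3.} Our main result is the following.

\begin{theore}\label{T:1}
For every connected complex reductive group $G$, every $g\geq2$ and every $k$,
we have
$$P_k\,IH^*(M_\Dol)=W_{2k}\,IH^*(M_B)=W_{2k+1}\,IH^*(M_B).$$
\end{theore}

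All connected components are included, so for $G=PGL_n$ this contains the theorem
of \cite{MS} and \cite{HMMS}. We do not treat character varieties twisted by a
central element, such as those of $SL_n$ in nonzero degree.

The next result is a step in the proof. It extends to all types the curious hard
Lefschetz theorem, proved by Mellit \cite{Me} for the smooth character varieties
of $GL_n$. Let $e\in H^2(M_\Dol)$ be the class of the determinant line bundle.

\begin{theore}\label{T:2}
Let $G$ be semisimple. Then $IH^*(M_B)$ is of Hodge--Tate type, and for all
$j,k\geq0$ the following map is an isomorphism:
$$e^k:\Gr^W_{2d-2k}IH^j(M_B)\longrightarrow \Gr^W_{2d+2k}IH^{j+2k}(M_B).$$
\end{theore}

\pt{0.4.} Thus $e$ is a Lefschetz operator for both filtrations. We construct an
operator $f$ of degree $-2$ such that
\begin{equation}\label{E:f}
fP_k\subset P_{k-2},\qquad fW_k\subset W_{k-4},\qquad [e,[e,f]]=-2e.
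\end{equation}
These properties force $[e,f]$ to split both filtrations. The idea of producing
an $\mathfrak{sl}_2$-triple from Hecke operators is taken from \cite{HMMS}. The new
point is that $f$ has a meaning on the character variety, so that its effect on
weights can be read off directly.

To see this we allow a pole at a point $x\in X$. When the residue is generic, the
cocharacter lattice acts on the moduli spaces by Hecke modifications at $x$. For
Higgs bundles this action preserves the Hitchin map; compare Yun's global Springer
theory \cite{Yun}. For local systems it becomes the monodromy in the eigenvalues at
$x$, and its logarithms lower the weight by two. The space $IH^*(M_B)$ is a
summand of the cohomology of these moduli spaces, by an argument from Springer
theory like the one in \cite{Me}. We obtain $f$ by taking a quadratic expression
in the logarithms, projecting it to this summand, and integrating over $x$.

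\pt{0.5.} Section 1 introduces the moduli space of connections with a moving pole
and its Hecke operators. Section 2 deals with weights and proves
Theorem~\ref{T:2}. In Section 3 we construct $f$ and compare the filtrations. The
group is semisimple in these three sections, and the appendix deduces the general
case.

Cohomology has rational coefficients. We identify a separated Deligne--Mumford
stack with its coarse space, and call it an orbifold if the stack is smooth. We
use freely the decomposition theorem, the relative hard Lefschetz theorem, and
mixed Hodge modules \cite{BBD}, \cite{Sa}.

\section{Connections with a moving pole}

\pt{1.1.} Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup. Set
$$r=\dim T,\qquad n=\dim G/B,\qquad D=2d+2n,$$
and note that $d=(g-1)(r+2n)$. Let $\Lambda$ be the cocharacter lattice of $T$,
with the form $(\lambda,\mu)=\sum_\alpha\langle\alpha,\lambda\rangle
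\langle\alpha,\mu\rangle$, where $\alpha$ runs over all roots.

Let $M\to\CC$ be Simpson's moduli space of semistable $G$-bundles with an
$\hbar$-connection, $\hbar\in\CC$. Its fibre at $0$ is $M_\Dol$, and its fibre at
$1$ is analytically isomorphic to $M_B$. We need two known facts.
\begin{enumerate}
\item[(M1)] Harmonic bundles give a homeomorphism $M\simeq M_\Dol\times\CC$ over
$\CC$, which is the nonabelian Hodge correspondence at $\hbar=1$
\cite[\S4]{Si2}.
\item[(M2)] The variety $M_B$ has pure dimension $2d$, and the open set of
irreducible representations is dense \cite{Li}. This set corresponds to the
stable locus of $M_\Dol$. It is a union of strata for the stratification of $M_B$
by conjugacy classes of stabilizers. The strata are holomorphic symplectic, and
$M_B$ is locally a product along each of them, see \cite{Go}, \cite[\S10]{Si1}.
\end{enumerate}
By (M1), the complex $\IC_M$ restricts to the intersection complex of each fibre.
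We write
$$\Ib=IH^*(M)=IH^*(M_\Dol)=IH^*(M_B).$$

\pt{1.2.} Consider the stack of quadruples $(x,\hbar,E,\nabla)$, where $x\in X$,
$E$ is a $G$-bundle on $X$, $\nabla$ is an $\hbar$-connection with at most a simple
pole at $x$, and $(E,\nabla)$ is semistable. The group $\Gm$ acts by scaling
$(\hbar,\nabla)$. The following is known, see \cite{HZ}, \cite{Fa}, \cite{Si1}.
\begin{enumerate}
\item[(M3)] This stack has a quasi-projective good moduli space $\Yb$, in which
$\lim_{z\to0}z\cdot y$ exists for every $y$. The Hitchin map from the locus
$\hbar=0$ to the vector bundle $A'\to X$ of logarithmic Hitchin bases is proper.
\end{enumerate}
The objects without pole give closed subvarieties $M\times X\subset\Yb$ and
$A\times X\subset A'$.

A one-parameter group of automorphisms of a semistable object acts trivially on
$\det R\Gamma(X,\ad E)^{-1}$, because its weight spaces in $\ad E$ have degree zero
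and $\ad E$ is self-dual. So a power of this line bundle descends to $\Yb$
\cite[\S10]{Al}. It is ample on $M_\Dol$ \cite{Fa}. We denote by $e$ the rational
class of the line bundle, and all its pull-backs. On the stack, the Riemann--Roch
theorem gives
\begin{equation}\label{E:e}
e=-\int_X\ch_2(\ad E).
\end{equation}

\pt{1.3.} A \textit{flag} for $(x,\hbar,E,\nabla)$ is a reduction of $E_x$ to $B$
such that the residue of $\nabla$ lies in the corresponding Borel subalgebra. Let
$\zeta\in\ten$ be the image of the residue. The stack of objects with a flag is
projective over the stack of 1.2, and it carries a line bundle $L_\xi$ for each
character $\xi$ of $T$.

Choose $\theta$ such that $L_\theta$ is relatively ample and $\theta$ vanishes on
no Weyl conjugate of a fundamental coweight. Let $Y$ be the $L_\theta$-semistable
locus, in the sense of geometric invariant theory relative to $\Yb$. The
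Hilbert--Mumford criterion is tested on the $\nabla$-invariant reductions of degree
zero to maximal parabolic subgroups. The weight of such a reduction is a value of
$\theta$ on a conjugate of a fundamental coweight, so it is nonzero. Hence all
points of $Y$ are stable, and $Y$ is a separated Deligne--Mumford stack. We have
maps
$$q:Y\to\Yb,\qquad \pi=(\zeta,\hbar):Y\to S=\ten\times\CC,$$
and $q$ is projective. We write $Y_s$, $Y_x$, $Y_{x,s}$ for the fibres over
$s\in S$ and $x\in X$.

The map $Y\to X\times S$ is smooth of relative dimension $D$. Indeed, its
deformation complex is given by $\nabla$, from the sections of $\ad E$ which lie in
the Borel subalgebra at $x$ to the sections of $\ad E\otimes K_X(x)$ with residue
in its nilradical. This complex is Serre self-dual. Its $\mathbb H^0$ vanishes by
stability, hence so does its $\mathbb H^2$.

Fix a finite Weyl-invariant set $\Xi$ of nontrivial characters of $T$ which
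contains the roots and a character of each standard maximal parabolic subgroup.
We call $s=(\zeta,\hbar)$ \textit{generic} if
$$\xi(\zeta)\notin\ZZ\hbar,\qquad \xi\in\Xi.$$
An invariant reduction to a maximal parabolic subgroup yields a line bundle with
an $\hbar$-connection, whose residue $\xi(\zeta)$ is $-\hbar$ times its degree. So
there are no such reductions if $s$ is generic. In this case every flagged
connection with parameter $s$ lies in $Y_s$, and $q$ is finite on $Y_s$.

\begin{lem}\label{L:const}
The restriction $H^*(Y)\to H^*(Y_s)$ is an isomorphism for every $s\in S$, and
$R^j\pi_*\QQ$ is the constant sheaf with fibre $H^j(Y)$. The same holds for
$Y_x\to S$.
\end{lem}

\begin{proof}
This is a version of \cite[\S1.3]{HR}. Let $S'\subset S$ be a linear subspace, and
put $Y'=\pi^{-1}(S')$. By (M3), the attracting sets of $\Gm$ stratify $Y'$. All
repelling sets lie in $Y_0$. By Braden's theorem \cite{Br}, the extension by zero
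of $\QQ$ from $Y'\setminus Y_0$ therefore has no cohomology with support in any
attracting set. Hence $H^*(Y')=H^*(Y_0)$, and the same holds equivariantly.

Now let $S'$ be the line through $s\neq0$. The graph of $\pi$ is transverse to
$Y'\times\{0\}\subset Y'\times S'$ and meets it along $Y_0$. Comparing the two
equivariant Gysin sequences, we see that restriction is an isomorphism
$$H^*(Y')=H^*_{\Gm}\big(Y'\times(S'\setminus0)\big)\longrightarrow
H^*_{\Gm}(Y'\setminus Y_0)=H^*(Y_s).$$
This proves the first claim. The Verdier dual of the adjunction map
$R\Gamma(Y,\QQ)\otimes\QQ_S\to R\pi_*\QQ$ has as its stalks the Poincar\'e duals
of the restriction maps. So it is an isomorphism. The proof for $Y_x$ is the same.
\end{proof}

We set $\Hb=H^*(Y)$, and identify this ring with each $H^*(Y_s)$.

\pt{1.4.} We now define the Hecke operators. Let $s$ be generic. On the formal
disc at $x$, an object of $Y_s$ has a unique $\nabla$-invariant reduction $E_T$ to
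$T$ which induces its flag. It is found order by order, by dividing by the numbers
$\alpha(\zeta)+k\hbar$. For $\lambda\in\Lambda$, replace $E_T$ by $E_T(\lambda x)$
and leave $(E,\nabla)$ unchanged away from $x$. This gives an isomorphism over $X$
$$\tau_\lambda:Y_{(\zeta,\hbar)}\longrightarrow Y_{(\zeta-\hbar\lambda,\hbar)},
\qquad\text{with}\quad \tau_\lambda\tau_\mu=\tau_{\lambda+\mu}.$$
Let $\kappa\in\Hb$ be the pull-back of $c_1(TX)$, and put
$$c_\alpha=c_1(L_\alpha),\qquad
c(\lambda)=\sum_\alpha\langle\alpha,\lambda\rangle\,c_\alpha .$$

\begin{prop}\label{P:hecke}
The ring automorphism $T_\lambda=\tau_\lambda^*$ of $\Hb$ is independent of the
generic parameter $s$. We have
$$T_\lambda(e)=e-c(\lambda)-\tfrac12(\lambda,\lambda)\,\kappa .$$
\end{prop}

\begin{proof}
The modification depends only on a finite jet of $E_T$. So it is defined in
families, as a map to the stack of all flagged connections, over the complement of
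finitely many hyperplanes $\xi(\zeta)=k\hbar$. Consider the points of $Y$ whose
image is not in $Y$. Their projection to $S$ is constructible and contains no
generic parameter, so it lies in finitely many such hyperplanes. Hence
$\tau_\lambda$ is a morphism $\pi^{-1}(S_\lambda)\to Y$, where $S_\lambda$ is
Zariski open and contains all generic parameters. For $a\in\Hb$, the class
$\tau_\lambda^*a$ defines a section of a constant sheaf on the connected set
$S_\lambda$. This proves the first claim.

Near $x$, the bundle $\ad E$ is the sum of a trivial bundle and of one line bundle
for each root $\alpha$. The modification twists this line bundle by
$\mathcal O(mx)$, where $m=\langle\alpha,\lambda\rangle$. This adds
$m\,c_\alpha+\frac12m(m+1)\kappa$ to the first Chern class of $R\Gamma(X,\ad E)$.
Summing over $\alpha$ gives the formula.
\end{proof}

\pt{1.5.} Next we relate $\Hb$ to $\Ib$. Let $Y^0\subset Y$ be the locus $\zeta=0$,
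and put $K=Rq_*\QQ_{Y^0}$.

\begin{prop}\label{P:summand}
$(a)$ The map $q$ is semismall on $Y_{x,(0,\hbar)}$ for all $x$ and $\hbar$.

$(b)$ There are morphisms of complexes on $\Yb$
$$\IC_M\boxtimes\QQ_X[-2n]\stackrel{i}{\longrightarrow}K
\stackrel{p}{\longrightarrow}\IC_M\boxtimes\QQ_X[-2n],\qquad p\circ i=1.$$
\end{prop}

\begin{proof}
Choose $\zeta_0$ such that $\xi(\zeta_0)\neq0$ for all $\xi\in\Xi$. The spaces
$Y_{x,(z\zeta_0,\hbar)}$ form a smooth family in $z$. For small $z\neq0$ the
parameter is generic, so $q$ is finite and $Rq_*\QQ[D]$ is perverse. Nearby cycles
preserve perversity and commute with $Rq_*$. Hence $Rq_*\QQ[D]$ is perverse for
$z=0$ as well, which is $(a)$.

It follows that $q$ is semismall on $Y^0$, so $K[D+2]$ is a semisimple perverse
sheaf. The variety $M\times X$ has pure dimension $D+2-2n$. Its stable points are
dense, and the fibre over such a point is the quotient of $G/B$ by a finite group.
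This fibre is irreducible of dimension $n$. So, on a dense open subset of
$M\times X$, the sheaf $R^{2n}q_*\QQ$ is constant of rank one. The decomposition
theorem for semismall maps gives $(b)$.
\end{proof}

We fix $i$ and $p$. They can be restricted to any value of $\hbar$ or of $x$. We use
the same letters for the induced maps between $\Ib\otimes H^*(X)$ and $\Hb$. They
commute with $e$, because this class comes from $\Yb$.

\pt{1.6.} The next lemma will let us check an identity on the stable locus
$U\subset M_\Dol$. We abbreviate $\IC=\IC_{M_\Dol}$.

\begin{lem}\label{L:parity}
A morphism $\IC\to\IC[2]$ which vanishes on $U$ is zero.
\end{lem}

\begin{proof}
We first show, by an argument of Kaledin \cite{Ka}, that the fibres of
$q:Y_{x,0}\to\Yb$ have no odd cohomology. The orbifold $Y_{x,0}$ is open in the
cotangent stack of the stack of $G$-bundles with a flag at $x$, so it is
symplectic. Let $\Omega^a$ be its sheaf of $a$-forms. By
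Proposition~\ref{P:summand}$(a)$, the complex $Rq_*\QQ[D]$ underlies a single Hodge
module. The graded pieces of its de Rham complex are the complexes
$Rq_*\Omega^a[D-a]$, and they lie in degrees $\leq0$ \cite{Sa}. Thus
$R^bq_*\Omega^a=0$ for $a+b>D$. Since $\Omega^a\simeq\Omega^{D-a}$, we get
$$R^bq_*\Omega^a=0,\qquad b>a .$$
Let $Z$ be a fibre. Apply the Hodge--de Rham spectral sequence to the preimage of a
small Stein neighbourhood of $q(Z)$. It shows that every class in $H^k(Z,\CC)$
comes from $\Omega^{\geq k/2}$, and so has Hodge filtration at least $k/2$. By
conjugation, the Hodge types $(a,b)$ of $H^k(Z)$ satisfy $a,b\geq k/2$. They also
satisfy $a+b\leq k$, because $Z$ is projective. So $H^k(Z)=0$ for odd $k$.

By Proposition~\ref{P:summand}$(b)$, the complex $\IC$ has no odd cohomology
sheaves. By (M2), the complement of $U$ is a union of strata of even codimension
$c>0$. Along such a stratum $\IC$ lies in degrees $<c$, hence in degrees
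$\leq c-2$. Let $\iota$ be the inclusion of this complement, viewed in $M_B$. We
have shown that $\iota^*\IC[2d]$ lies in perverse degrees $\leq-2$. By duality,
$\iota^!\IC[2d]$ lies in perverse degrees $\geq2$. Hence
$\Hom(\iota^*\IC,\iota^!\IC[2])=0$. This group surjects onto the kernel of the
restriction to $U$.
\end{proof}

\section{Character varieties and weights}

\pt{2.1.} For $x\in X$, let $\Rb_x$ be the character variety of $X\setminus x$. It
contains $M_B$ as a closed subvariety. Consider the stack of $G$-local systems on
$X\setminus x$ with a flat reduction to $B$ on a punctured disc around $x$. Let
$R_x$ be its $L_\theta$-stable locus relative to $\Rb_x$, defined as in 1.3. We have
algebraic maps
$$q:R_x\to\Rb_x,\qquad \mu:R_x\to T,$$
where $q$ is projective and $\mu$ is the image in $T$ of the monodromy around $x$.
Put $R_{x,t}=\mu^{-1}(t)$. Moving $x$ along a path gives algebraic isomorphisms of
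all these data. They depend only on the homotopy class of the path, and they are
the identity on $M_B$.

Let $\ten^\circ$ be the set of $\zeta$ such that $(\zeta,1)$ is generic, and let
$\ten^+$ be the union of $\ten^\circ$ with a small ball around $0$. For
$\zeta\in\ten^+$, no $\alpha(\zeta)$ is a nonzero integer. So a connection with this
parameter has the local form $d+\mathrm{Res}(\nabla)\,dz/z$, holomorphically in
families, and taking monodromy is an equivalence with flagged local systems, see
\cite{Bo}. It respects stability. Indeed, for $\zeta\in\ten^\circ$ there are no
invariant parabolic reductions, and for small $\zeta$ they all have degree zero. We
get homeomorphisms
\begin{equation}\label{E:RH}
Y_{x,(\zeta,1)}\simeq R_{x,t},\qquad t=\exp(-2\pi\sqrt{-1}\,\zeta),
\end{equation}
which form an isomorphism of families over $X\times\ten^+$. For $\zeta=0$ they
identify the two maps $q$ and their images. For $\zeta\in\ten^\circ$ they turn
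$\tau_\lambda$ into the identity of $R_{x,t}$.

\pt{2.2.} We fix $x$ until the end of 2.4. Let $\gamma$ be a loop around $x$, and
set
$$V=\{\rho\in\Hom(\pi_1(X\setminus x),G)\;;\;\rho(\gamma)\in B\}.$$
Let $V_t$ be the fibre of $\mu:V\to T$ at $t$. Assume that $\xi(t)\neq1$ for all
$\xi\in\Xi$. Then $R_{x,t}=[V_t/B]$. So $V_t$ is smooth of dimension $D+r+n$, the
torus $T$ acts on it with finite stabilizers, and $H^*(R_{x,t})=H_T^*(V_t)$. The
following decomposition is modelled on Mellit's for $GL_n$ \cite{Me}.

\begin{lem}\label{L:cells}
For $t$ in a dense Zariski open subset of $T$, the variety $V_t$ has a finite
filtration by closed $T$-stable subsets whose successive differences have the form
$$C\simeq\Theta\times\Aff^l.$$
Here $\Theta$ is a finite union of translates of a torus. The group $T$ acts on
$\Theta$ by translations with finite stabilizers, the projection $C\to\Theta$ is
equivariant, and
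$$\dim\Theta/T=D-2\,\mathrm{codim}\,C.$$
\end{lem}

\begin{proof}
Cut $X$ along $2g$ loops based at $x$ into a $4g$-gon, and trivialize the local
system on this polygon. A point of $V$ then consists of a point of $G/B$ at each
corner, the first one being $B$, and of $2g$ elements of $G$. The $j$th element
carries the two flags at the ends of one side to the two flags at the ends of the
side paired with it.

Fix the relative position $w_j$ of each of these pairs, and a reduced word for
$w_j$. Inserting the corresponding galleries, we get a closed gallery of length
$\ell=2\sum_j\ell(w_j)$ which starts at $B$. Now fix the Bruhat cell of each flag in
this gallery, as in \cite{Deo}. Suppose that a flag lies in the cell of $u$ and that
the next step has type $\sigma$. The next flag then varies in an affine line. If
$u\sigma>u$, the whole line lies in the cell of $u\sigma$. If $u\sigma<u$, one point
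lies in the cell of $u\sigma$, and its complement $\Gm$ lies in the cell of $u$. Let
$a$ be the number of steps of this last kind. As the gallery is closed, it has
$(\ell-a)/2$ ascents.

Given the flags, the $j$th gluing element varies in a torsor under an extension of
$T$ by a unipotent group of dimension $n-\ell(w_j)$. Affine line bundles and
$\Gm$-torsors over a product of a torus and an affine space are trivial. So the
resulting stratum of $V$ is
$$C'\simeq\Gm^{\,a+2gr}\times\Aff^{2gn-a/2}.$$
These strata are $T$-stable, and the Bruhat order on the successive choices
arranges them in a filtration by closed subsets.

An invertible function on $C'$ is a constant times a character of the torus factor.
Hence $T$ acts on this factor by translations, and $\mu|_{C'}$ is a translate of a
homomorphism from it to $T$. Take $t$ outside the images of those maps $\mu|_{C'}$
which are not surjective. Then $C=C'\cap V_t$ is either empty or equal to
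$\Theta\times\Aff^{2gn-a/2}$, with $\dim\Theta=a+(2g-1)r$. A subtorus of $T$ acting
trivially on $\Theta$ has a fixed point in each fibre of $C\to\Theta$, so it is
trivial. Finally,
$$\mathrm{codim}\,C=(2g-1)n-a/2,\qquad \dim\Theta/T=a+(2g-2)r,$$
while $D=(2g-2)r+(4g-2)n$.
\end{proof}

\pt{2.3.} To compute $e$ on these strata we use the fact that Goldman's form
\cite{Go} is logarithmic. The argument refines Shende's computation of the weights
of tautological classes \cite{Sh}.

\begin{lem}\label{L:log}
Let $\Sigma$ be a closed oriented surface, $C$ a smooth affine variety, and
$C\to\Hom(\pi_1\Sigma,G)$ a morphism. Let $E$ be the associated bundle on
$C\times\Sigma$. Let $\omega$ be the $2$-form on $C$ obtained by pulling back the cup
product pairing on $H^1(\Sigma,\ad E)$. Then $\omega$ has logarithmic poles at
infinity, and its class is a nonzero multiple of $\int_\Sigma\ch_2(\ad E)$.
\end{lem}

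\begin{proof}
Let $\Sigma_\bullet$ be the nerve of a finite good cover of $\Sigma$. The transition
functions $g_{ab}$ of $\ad E$ are regular functions on $C$. They define an algebraic
vector bundle on the smooth simplicial variety $C\times\Sigma_\bullet$, so its class
$\ch_2$ lies in $F^2H^4$ \cite[\S9.1]{De}. The cohomology of $\Sigma_\bullet$ has
type $(0,0)$. Hence $\int_\Sigma\ch_2$ lies in $F^2H^2(C)$, which is the space of
logarithmic $2$-forms on $C$. This form is the image of $\ch_2$ under the natural
map
$$F^2H^4(C\times\Sigma_\bullet)\longrightarrow
H^2(C\times\Sigma_\bullet,\Omega^2)=\Omega^2(C)\otimes H^2(\Sigma,\CC).$$
That image is the Chern character in Hodge cohomology. Up to a nonzero constant, it
is the trace of the square of the Atiyah cocycle $g_{ab}^{-1}dg_{ab}$. On a tangent
vector to $C$, this cocycle gives the corresponding deformation class in
$H^1(\Sigma,\ad E)$. So the form is a nonzero multiple of $\omega$.
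\end{proof}

\pt{2.4.} Fix an element $t$ of finite order $m$ in the open set of
Lemma~\ref{L:cells}. Such elements exist, since torsion points are Zariski dense.

\begin{prop}\label{P:CHL}
The mixed Hodge structure $H^*(R_{x,t})$ is of Hodge--Tate type, and for all
$j,k\geq0$ the following map is an isomorphism:
$$e^k:\Gr^W_{D-2k}H^j(R_{x,t})\longrightarrow\Gr^W_{D+2k}H^{j+2k}(R_{x,t}).$$
\end{prop}

\begin{proof}
The map is defined because $H^2$ has weights at most $4$. Let $C$ be a stratum of
codimension $b$. We claim that $e$ restricts to a nondegenerate class in
$H_T^2(C)=H^2(\Theta/T)$, on each component.

Choose a finite Galois cover $X'\to X$ which is branched only over $x$, with
ramification index $m$. One may use a map from $\pi_1(X\setminus x)$ onto the
Heisenberg group over $\ZZ/m$. The local systems in $V_t$ pull back to local systems
$E'$ on the closed surface $X'$. In terms of \eqref{E:RH}, the bundle $E'$ is obtained
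from the pull-back of $E$ by the modification of type $m\zeta\in\Lambda$ at each
point over $x$. By \eqref{E:e} and the computation in Proposition~\ref{P:hecke}, the
class $-\int_{X'}\ch_2(\ad E')$ differs from $\deg(X'/X)\,e$ by a combination of the
classes $c_\alpha$. These vanish in $H^2(V_t)$.

By Lemma~\ref{L:log}, the image of $e$ in $H^2(C)$ is therefore a nonzero multiple
of the class of the logarithmic form $\omega|_C$. A logarithmic form on
$\Theta\times\Aff^l$ is the pull-back of a form which is translation invariant on
each component of $\Theta$. So the rank of the class of $\omega|_C$ equals the rank
of this form at a point.

The tangent space of $R_{x,t}$ is the space of Galois invariants in
$H^1(X',\ad E')$, and the cup product is nondegenerate on it. Hence $\omega$ has rank
$D$ at every point of $V_t$, and $\omega|_C$ has rank at least
$D-2b=\dim\Theta/T$. This proves the claim.

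The cohomology of each component of $\Theta/T$ is an exterior algebra on $D-2b$
classes of type $(1,1)$. By the claim, $H^{*-2b}_T(C)(-b)$ has both properties in the
proposition. These properties pass through the Gysin sequences of the filtration, by
the exactness of $\Gr^W$ and the five lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
By Lemma~\ref{L:const} and \eqref{E:RH}, the sheaves $R^j\mu_*\QQ$ are local systems
with fibres $H^j(R_{x,t})$ on the image of $\ten^+$. They are therefore local systems
on a Zariski open set containing this image. There they underlie graded-polarizable
variations of mixed Hodge structure. Hence the weight filtration and the Hodge
numbers are constant over the connected set $\ten^+$. The class $e$ is a flat
section. So Proposition~\ref{P:CHL} holds for $R_{x,1}$.

Restrict $i$ and $p$ to the point $x$ and to $\hbar=1$. They become morphisms between
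the perverse sheaves $\IC_{M_B}[2d]$ and $Rq_*\QQ_{R_{x,1}}[D]$ on $\Rb_x$. These
underlie pure Hodge modules of weights $2d$ and $D$. On each component of $M_B$, the
multiplicity space of the first one in the second one is $H^{2n}(G/B)=\QQ(-n)$. So
$i$ and $p$ exhibit $IH^{*-2n}(M_B)(-n)$ as a direct summand of the mixed Hodge
structure $H^*(R_{x,1})$. They commute with $e$, and $D-2n=2d$.
\end{proof}

\pt{2.5.} We now let $x$ vary. In the next statement \textit{all of $H^*(X)$ is
placed in weight zero}, and $\Ib$ has the weight filtration of $IH^*(M_B)$.

\begin{prop}\label{P:weights}
There is a finite increasing filtration $W$ of $\Hb$ with the following properties.

$(a)$ The map $i:\Ib\otimes H^*(X)\to\Hb$ sends $W_k$ into $W_{k+2n}$, and $p$ sends
$W_{k+2n}$ into $W_k$.

$(b)$ There is a sublattice $\Lambda'\subset\Lambda$ of finite index such that
$(T_\lambda-1)W_k\subset W_{k-2}$ for all $\lambda\in\Lambda'$.
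\end{prop}

\begin{proof}
We replace $X$ by an algebraic variety whose cohomology has weight zero. Choose a
triangulation of $X$, with set of vertices $\mathcal V$, and put
$$X_\Delta=\Big\{u\in\CC^{\mathcal V}\;;\;\sum_v u_v=1,\ \text{and the support of $u$
is a simplex}\Big\}.$$
This is a union of affine spaces, one for each simplex. The surface $X$ is its set
of nonnegative real points. The inclusion $X\subset X_\Delta$ is a homotopy
equivalence, and $H^*(X_\Delta)$ has type $(0,0)$.

Over the Zariski open set $\{u_v\neq0\}$, take the trivial family with fibre $R_v$.
Glue these families by the algebraic isomorphisms of 2.1 attached to the edges. We
get a Zariski locally trivial family $R_\Delta\to X_\Delta$, whose restriction to $X$
is the family of the spaces $R_x$. In the same way we get algebraic maps
$$\mu:R_\Delta\to T,\qquad q:R_\Delta\to\Rb_\Delta\supset M_B\times X_\Delta .$$
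By \eqref{E:RH}, each $\zeta\in\ten^+$ gives an isomorphism
$\Hb\simeq H^*(R_{\Delta,t})$. As in the proof of Theorem~\ref{T:2}, these groups form
a graded-polarizable variation of mixed Hodge structure. So the weight filtration
induced on $\Hb$ is independent of $\zeta$. We take it as $W$.

To prove $(a)$, take $\zeta=0$, and consider the two complexes
$\IC_{M_B}\boxtimes\QQ[-2n]$ and $Rq_*\QQ_{R_{\Delta,1}}$ on $\Rb_\Delta$. Locally on
$X_\Delta$ both are pulled back from a fibre. So the direct image on $X_\Delta$ of
their $R\mathcal Hom$, in either direction, has locally constant cohomology. Hence
$i$ and $p$ extend uniquely from $X$ to $X_\Delta$.

On a fibre, both complexes are perverse up to the same shift, so there are no
negative $\mathrm{Ext}$ groups between them. Therefore the global $\Hom$ groups
inject into those of a fibre, and these injections are morphisms of mixed Hodge
structures. By the proof of Theorem~\ref{T:2}, the $\Hom$ groups of a fibre are pure,
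of weight $2n$ for $i$ and $-2n$ for $p$. The action of a $\Hom$ group on
hypercohomology is a morphism of mixed Hodge structures. This gives $(a)$.

For $(b)$, the map $\zeta\mapsto t$ is a covering of $\ten^\circ$ onto its image, with
group $\Lambda$. By the last assertion of 2.1, the operators $T_\lambda$ are the
monodromy operators of our variation. Cover $R_{\Delta,t}$ by its restrictions to the
affine spaces in $X_\Delta$. The Mayer--Vietoris spectral sequence and
Proposition~\ref{P:CHL} show that the variation is of Hodge--Tate type. So
$\Gr^W_k\Hb=0$ for odd $k$. For even $k$, the monodromy on $\Gr^W_k\Hb$ preserves a
lattice and a definite form, hence is finite. Let $\Lambda'$ be the kernel of the
action of $\Lambda$ on $\Gr^W\Hb$.
\end{proof}

\section{The comparison}

\pt{3.1.} For $\lambda\in\Lambda'$ the ring automorphism $T_\lambda$ is unipotent. So
$N_\lambda=\log T_\lambda$ is a derivation of $\Hb$, and it is a polynomial in
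$T_\lambda$. Choose an orthogonal basis $\lambda_1,\dots,\lambda_r$ of
$\Lambda\otimes\QQ$ contained in $\Lambda'$. We define
$$\Omega=\frac12\sum_{j=1}^r\frac{N_{\lambda_j}^2}{(\lambda_j,\lambda_j)},
\qquad\qquad
f(a)=\int_X p\,\Omega\, i\,(a\otimes1),\quad a\in\Ib .$$

\begin{prop}\label{P:f}
The operator $f$ has the three properties \eqref{E:f}.
\end{prop}

\begin{proof}
\textit{Weights.} By Proposition~\ref{P:weights}$(b)$, each $N_\lambda$ lowers $W$ by
$2$, so $\Omega$ lowers $W$ by $4$. Since $H^*(X)$ has weight zero,
Proposition~\ref{P:weights}$(a)$ gives $fW_k\subset W_{k-4}$.

\smallskip
\textit{Perversity.} Let $\zeta_0$ be as in the proof of
Proposition~\ref{P:summand}, and let $Y'$ be the preimage in $Y$ of the line
$\{(z\zeta_0,0)\}\subset S$. By (M3), the Hitchin map and the coordinate $z$ give a
proper map $h':Y'\to A'\times\CC$. Put $\mathcal F=Rh'_*\QQ$. Since $Y'$ is smooth
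over $\CC$, the nearby cycles of $\mathcal F$ along $z=0$ are its restriction
$\mathcal F_0$.

Over $z\neq0$, the map $\tau_\lambda$ is an automorphism of $Y'$ which commutes with
$h'$. It therefore acts on the nearby cycles, that is, on the complex $\mathcal F_0$
on $A'$. The induced action on $H^*(A',\mathcal F_0)=\Hb$ is $T_\lambda$. Indeed, the
base change of $Y'$ to the universal cover of $\CC^\times$ has cohomology $\Hb$, on
which $\tau_\lambda$ acts by $T_\lambda$. The natural map from this cohomology to
that of the nearby cycles is equivariant, and it is the identity of $\Hb$ by
Lemma~\ref{L:const}.

Thus $\Omega$, being a polynomial in the $T_\lambda$, is induced by an endomorphism of
$\mathcal F_0$. Composing it with the direct images of $i$ and $p$ at $\hbar=0$, we
get an endomorphism of $Rh_*\IC\boxtimes\QQ_X$ on $A\times X$. Push it forward to
$A$, and compose with the unit $\QQ\to R\Gamma(X,\QQ)$ and the trace
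$R\Gamma(X,\QQ)\to\QQ[-2]$. We see that $f$ is induced by a morphism
$$Rh_*\IC\longrightarrow Rh_*\IC[-2].$$
Such a morphism maps ${}^p\tau_{\leq k}Rh_*\IC$ to
$({}^p\tau_{\leq k-2}Rh_*\IC)[-2]$. Hence $fP_k\subset P_{k-2}$.

\smallskip
\textit{The relation.} Apply Proposition~\ref{P:hecke} to $k\lambda$ and take the
coefficient of $k$. This gives $N_\lambda(e)=-c(\lambda)$. As $N_\lambda$ is a
derivation, we have $[e,N_\lambda]=c(\lambda)$, and so
$[e,[e,N_\lambda^2]]=2c(\lambda)^2$. Let $\beta\in H^4(Y)$ be the class $\ch_2$ of the
fibre of $\ad E$ at the pole. Then
$$[e,[e,\Omega]]=\sum_j\frac{c(\lambda_j)^2}{(\lambda_j,\lambda_j)}
=\sum_\alpha c_\alpha^2=2\beta .$$
The class $e$ commutes with $i$ and $p$, and it restricts to $e\otimes1$ on
$M\times X$. Therefore
$$[e,[e,f]](a)=2\int_X p\,\beta\, i\,(a\otimes1).$$
At $\hbar=0$, the operator on the right is induced by a morphism $\IC\to\IC[2]$ on
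$M_\Dol$. We compute this morphism on $U$. Over the open set of stable points of
$\Yb$ the stack of 1.2 is Deligne--Mumford, so $\beta$ is pulled back from this open
set. There it commutes with $i$ and $p$. Hence, over $U\times X$, the morphism
$p\beta i$ is the multiplication by $\ch_2(\ad E)$. By \eqref{E:e}, our morphism
equals $-2e$ on $U$. By Lemma~\ref{L:parity}, it equals $-2e$.
\end{proof}

\pt{3.2.} It remains to see that \eqref{E:f} determines the two filtrations.

\begin{lem}\label{L:sl2}
Let $F$ be a finite increasing filtration of a finite dimensional $\QQ$-vector
space. Let $e,f$ be operators such that
$$eF_k\subset F_{k+2},\qquad fF_k\subset F_{k-2},\qquad [e,[e,f]]=-2e.$$
Assume that $e^k:\Gr^F_{d-k}\to\Gr^F_{d+k}$ is an isomorphism for all $k\geq0$. Then
$$F_k=\bigoplus_{j\leq k}\mathrm{Ker}\big([e,f]-(j-d)\big).$$
\end{lem}

\begin{proof}
On $\Gr^F$, the operator $e$ belongs to an $\mathfrak{sl}_2$-triple $(e,h_0,f_0)$ in
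which $h_0$ acts on $\Gr^F_j$ by $j-d$. The element $\Gr f-f_0$ of
$\mathrm{End}(\Gr^F)$ has weight $-2$, and it is killed by $(\ad\,e)^2$. In a finite
dimensional representation of $\mathfrak{sl}_2$, the square of the raising operator
is injective in weight $-2$. Hence $\Gr f=f_0$. So $[e,f]$ preserves $F$ and acts on
$\Gr^F_j$ by the scalar $j-d$. These scalars are distinct, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1} for semisimple $G$]
The Lefschetz hypothesis of Lemma~\ref{L:sl2} holds for $F_k=P_k$ by the relative
hard Lefschetz theorem, since $e$ is ample on $M_\Dol$. It holds for $F_k=W_{2k}$ by
Theorem~\ref{T:2}. By Proposition~\ref{P:f}, the lemma applies to both filtrations
with the same operators $e$ and $f$. Hence $P_k=W_{2k}$. Finally $W_{2k}=W_{2k+1}$,
because $IH^*(M_B)$ is of Hodge--Tate type.
\end{proof}

\appendix

\section{Groups with positive dimensional centre}

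\pt{A.1.} If $G$ is a torus, then $M_B$ is a torus and $h$ is a trivial fibration in
abelian varieties. Both $P_k$ and $W_{2k}=W_{2k+1}$ are then the sum of the
cohomology groups of degree at most $k$. Both filtrations are compatible with the
K\"unneth formula. So Theorem~\ref{T:1} holds for the product of a semisimple group
and a torus.

\pt{A.2.} Let $G$ be any connected reductive group, and let $G'$ be the product of
its derived group and its connected centre. Let $Z$ be the kernel of the isogeny
$G'\to G$, and put $\Gamma=\Hom(\pi_1X,Z)$. Every representation of $\pi_1X$ in $G$
lifts to $G'$, since multiplying the generators by central elements does not change
their commutators. Hence $M_B(G)=M_B(G')/\Gamma$.

The nonabelian Hodge correspondence is compatible with the isogeny and with the
action of $\Gamma$. So $M_\Dol(G')/\Gamma\to M_\Dol(G)$ is a homeomorphism over the
common Hitchin base. Therefore the intersection cohomology for $G$, with its two
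filtrations, is the $\Gamma$-invariant part of the intersection cohomology for $G'$.
This completes the proof of Theorem~\ref{T:1}.

\end{document}
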